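\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\sD}{\mathcal D}
\newcommand{\sM}{\mathcal M}
\newcommand{\sX}{\mathcal X}
\newcommand{\K}{\mathsf K}
\newcommand{\one}{\mathbf 1}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\Be}{\mathrm{Be}}
\newcommand{\id}{\mathrm{id}}
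\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ul}{\underline}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{On ambidexterity for Morava motives of stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the motivic form of the Hopkins--Lurie ambidexterity theorem in characteristic zero. For an \'etale-locally constant stack with $\pi$-finite fibres, homology and cohomology agree in algebraic Morava $K$-theory, with arbitrary coefficients. We deduce Poincar\'e duality for all smooth proper Deligne--Mumford stacks, at every prime and every height.
\end{abstract}

\maketitle

\section{Introduction}

Poincar\'e duality for a Deligne--Mumford stack usually requires rational coefficients. The stack $B\mu_p$ is smooth and proper of dimension zero, yet its Chow groups modulo $p$ are nonzero in every codimension. In topology this defect disappears when ordinary cohomology is replaced by Morava $K$-theory. That was proved for finite groups in \cite{GS96,HS96}, for orbifolds in \cite{Che13}, and for $\pi$-finite spaces in \cite{HL13}, where it is called \emph{ambidexterity}. The orbifold case underlies the Gromov--Witten invariants of \cite{AMS23}.

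This note settles, in characteristic zero, the question whether these theorems hold for \emph{algebraic} Morava $K$-theory. They do not carry over formally, because the algebraic theory does not satisfy \'etale descent (Remark \ref{R:descent}). In particular, a nontrivial gerbe cannot be treated by trivializing it.

Fix a prime $p$ and an integer $n\geq1$. Let $v_i$ be the coefficient of $t^{p^i}$ in the $p$-series of the universal formal group law, so that $v_0=p$. For a stack $X$, let $\sM(X)$ be the limit, over all schemes $S\to X$, of the $\infty$-categories of $\MGL$-modules in $\mathrm{SH}(S)$. Put
\[
\K=\MGL[v_n^{-1}]/(v_0,\dots,v_{n-1}),
\]
and let $\sD(X)$ be the localization of $\sM(X)$ that kills the objects $M$ with $\K\otimes M=0$. In topology the same construction gives the $K(n)$-local $\MU$-modules.

\begin{definition}
A space is \emph{$m$-finite} if it is $m$-truncated and has finitely many components and finite homotopy groups. A morphism of stacks $X\to Y$ is \emph{$m$-finite} if, \'etale locally on every scheme over $Y$, it is the constant stack on an $m$-finite space. In both cases \emph{$\pi$-finite} means $m$-finite for some $m$.
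\end{definition}

Motivic ambidexterity is known for smooth proper morphisms of schemes \cite{Ayo07,CD19}, and so for finite \'etale morphisms. Motives of Deligne--Mumford stacks with rational coefficients are treated in \cite{Toe00}. The closest integral result that we know is the motivic Adams isomorphism of \cite{GH23}, which concerns free actions of finite groups. We have not seen the following theorem recorded as a formal conjecture, and we know of no earlier proof of it even for $\mu_p$-gerbes.

\begin{theorem}\label{T:main}
Let $f\colon X\to Y$ be a $\pi$-finite morphism of stacks over $\Q$. Then $f^*\colon\sD(Y)\to\sD(X)$ has a left adjoint $f_\sharp$, and the norm map $f_\sharp\to f_*$ is an equivalence.
\end{theorem}

For classifying stacks of finite groups, this is the vanishing of the motivic Tate construction. It leads to the algebraic counterpart of the theorem of \cite{Che13}. No global quotient presentation is assumed.

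\begin{theorem}\label{T:PD}
Let $S$ be a scheme of finite type over a field of characteristic zero. Let $f\colon\sX\to S$ be a smooth proper Deligne--Mumford stack of relative dimension $d$. Then $f_\sharp\simeq f_*(d)[2d]$ on $\sD(\sX)$. The motive $M(\sX)=f_\sharp\one$ is dualizable in $\sD(S)$, with dual $M(\sX)(-d)[-2d]$. In particular, over a field, algebraic Morava $K$-theory satisfies
\[
K(n)^{a,b}(\sX)\cong K(n)_{2d-a,\,d-b}(\sX).
\]
\end{theorem}

The norm formalism is that of \cite{HL13}, and descent along a map with an invertible integral is an idea of \cite{CSY22}. Nilpotence of Euler classes is used as in \cite{GS96}. The new ingredients are a fundamental class for nontrivial $\mu_p$-gerbes (Proposition \ref{P:gerbe}) and a Weil restriction that reduces nontrivial higher gerbes to lower ones. We use Betti realization, and make no claim in positive characteristic.

\medskip
\noindent\textbf{Conventions.} Schemes are quasi-compact and quasi-separated over $\Q$, of size bounded by a fixed large cardinal. A stack is an \'etale sheaf of spaces on them, and $\ul A$ is the constant stack on a space $A$. We write $\Lambda=\MU_*[v_n^{-1}]$ and $I=(v_0,\dots,v_{n-1})\subset\Lambda$. The unit object is $\one$, and $e(V)$ is the top Chern class of a vector bundle $V$. Thom isomorphisms and the projective bundle formula hold on stacks, since they are defined by universal classes and can be checked on schemes.

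\section{Norm maps of $\pi$-finite morphisms}

A family of morphisms $Y_i\to Y$ is a \emph{Nisnevich covering} if every map from a scheme to $Y$ lifts, Nisnevich locally, to some $Y_i$. The functor $\sM$ turns colimits of Nisnevich sheaves into limits. Hence pullback to a Nisnevich covering is conservative on $\sM$ and on $\sD$. Three examples will be used throughout.

\begin{example}\label{E:basic}
The $0$-finite morphisms are the finite \'etale ones. The gerbe of a class in $H^{m+1}_{\text{\'et}}(S,\Z/p)$ is $m$-finite over $S$. A map of $\pi$-finite spaces with $m$-finite fibres induces an $m$-finite morphism of constant stacks. The diagonal of an $m$-finite morphism is $(m-1)$-finite.
\end{example}

\begin{example}\label{E:universal}
Let $A$ be $\pi$-finite. Then $B\Aut(A)$ is $\pi$-finite, and the automorphism sheaf of $\ul A$ is $\ul{\Aut(A)}$. Indeed, maps into a truncated sheaf can be computed on a finite skeleton of $A$, and the constant sheaf functor is left exact. So every $\pi$-finite morphism with fibre $A$ is a base change of $\ul{A_{h\Aut(A)}}\to\ul{B\Aut(A)}$. In general the target of a $\pi$-finite morphism is a disjoint union of pieces on which the fibre is fixed.
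\end{example}

\begin{example}\label{E:GL}
Let $G\subset\GL_N(\Q)$ be finite. Then $\GL_N/G\to\ul{BG}$ is a $\GL_N$-torsor. It is therefore a Nisnevich covering by a smooth affine scheme.
\end{example}

\begin{lemma}\label{L:cover}
Let $A$ be a $\pi$-finite space. The morphisms $\ul{B\Gamma}\to\ul A$ induced by maps of spaces $B\Gamma\to A$, with $\Gamma$ a finite group, form a Nisnevich covering.
\end{lemma}

\begin{proof}
Let $S$ be henselian local. Its strict henselization is the limit of its connected finite Galois covers $S_i$, with groups $\Gamma_i$. Thus $\colim_i\ul A(S_i)=A$. For every $i$, the space $\ul A(S)$ is the totalization of $\ul A(S_i\times\Gamma_i^\bullet)$. Filtered colimits commute with totalizations of uniformly truncated spaces, so
\[
\ul A(S)=\colim_i\Map(B\Gamma_i,A).
\]
Hence $S$-points lift. The lifts spread out to Nisnevich neighbourhoods, because truncated constant stacks commute with filtered colimits of rings.
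\end{proof}

Call $f\colon X\to Y$ \emph{admissible} if, for every scheme $S\to Y$, the sheaf $X_S$ lies in the closure of the smooth $S$-schemes under colimits of Nisnevich sheaves over $S$. Colimits are universal, so admissibility is stable under base change and composition. Taking \v{C}ech nerves gives two further properties. Admissibility can be checked on a Nisnevich covering of $Y$. Also, $f$ is admissible if $X$ has a Nisnevich covering $(g_i)$ with all $g_i$ and $fg_i$ admissible. The next lemma applies the method of \cite{DH23,CDA24}.

\begin{lemma}\label{L:sharp}
If $f\colon X\to Y$ is admissible, then $f^*$ has a left adjoint $f_\sharp$, on $\sM$ and on $\sD$, which satisfies base change and the projection formula. Every $\pi$-finite morphism is admissible, and so is the morphism in Theorem \ref{T:PD}.
\end{lemma}

\begin{proof}
Let $Y$ be a scheme. For $\sM$, the first assertion holds for smooth $Y$-schemes. It passes to a colimit $X=\colim X_i$, with
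\begin{equation}\label{eq:sharp}
f_\sharp M=\colim_i f_{i\sharp}(M|_{X_i}).
\end{equation}
By base change, it then passes to the limit over the schemes mapping to a general $Y$. Both $f^*$ and $f_\sharp$ commute with $\K\otimes-$, so the assertion descends to $\sD$.

We show that $m$-finite morphisms are admissible by induction on $m$. The case $m\leq0$ is clear. By Example \ref{E:universal} and Lemma \ref{L:cover}, we may assume that $f$ is induced by a map $A\to B\Gamma$. If $m=1$, cover the components of $\ul A$ as in Example \ref{E:GL}. If $m\geq2$, use the covering of Lemma \ref{L:cover}: each $BG\to A$ is $(m-1)$-finite, and each $BG\to B\Gamma$ is $1$-finite.

Finally, the stack in Theorem \ref{T:PD} has a smooth affine atlas with Nisnevich local sections \cite[Thm.~1.2 and \S3.4]{DH23}.
\end{proof}

Passing to right adjoints, pullback along an admissible morphism commutes with every direct image $f_*$.

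We recall the norm map from \cite[\S4.1]{HL13}. Equivalences are declared ambidextrous. Let $f\colon X\to Y$ be $\pi$-finite, and suppose that its diagonal $\delta$ is ambidextrous, with associated map $\mu_\delta\colon\id\to\delta_\sharp\delta^*$. Define
\[
\nu_f\colon f^*f_\sharp\simeq\pr_{1\sharp}\pr_2^*\xrightarrow{\ \mu_\delta\ }\pr_{1\sharp}\delta_\sharp\delta^*\pr_2^*\simeq\id .
\]
The \emph{norm} $\Nm_f\colon f_\sharp\to f_*$ is the adjoint of $\nu_f$. The morphism $f$ is \emph{ambidextrous} if the norm of every base change of $f$ is an equivalence on $\sD$. In that case $\mu_f\colon\id\to f_\sharp f^*$ is the unique map with $\nu_f\circ f^*\mu_f=\id$. We need two formal facts.
\begin{enumerate}
\item[(F1)] Norms compose: $\Nm_{fq}=f_*\Nm_q\circ\Nm_fq_\sharp$ \cite[\S4.2]{HL13}. In particular, composites of ambidextrous morphisms are ambidextrous.
\item[(F2)] Let $\Phi$ be a family of functors that commutes with pullbacks, and for which the induced maps $f_\sharp\Phi\to\Phi f_\sharp$ are equivalences. Then $\Phi$ preserves $\nu_f$ and $\mu_f$, whenever these are defined on both sides. This follows by induction, since $\nu_f$ is built from $\mu_\delta$, and $\mu_f$ is determined by $\nu_f$.
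\end{enumerate}
Fact (F2) applies to any base change, to $-\otimes N$ for $N\in\sD(Y)$, and to $g_\sharp$ for an admissible $g$ with target $Y$. In particular, $\nu_f$ and $\mu_f$ are $\sD(Y)$-linear.

The finite Koszul object $\MGL/(v_0,\dots,v_{n-1})$ is self-dual up to a twist and a shift. It follows that every object $\K\otimes N$ is local for the localization $\sM\to\sD$. So $\K$ has the same endomorphisms in $\sM$ and in $\sD$, and $\K\otimes-$ is conservative on $\sD$. In $\sD$ the element $v_n$ is invertible, so $\K$ is dualizable. The algebra $E=\K\otimes\K^\vee$ is therefore dualizable, and $E\otimes-$ is conservative. Note also that $I$ acts nilpotently on $\K$.

The following lemma reduces ambidexterity to the existence of a single homology class.

\begin{lemma}\label{L:criterion}
Let $f\colon X\to Y$ be $\pi$-finite with ambidextrous diagonal, and let $R$ be $\one$ or $E$. Suppose that there is a map $\mu\colon\one\to R\otimes f_\sharp\one$ such that
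\[
\epsilon=(R\otimes\nu_f)\circ f^*\mu\colon\one_X\to R
\]
is a unit of the ring $[\one_X,R]$. Then $f$ is ambidextrous.
\end{lemma}

\begin{proof}
The hypothesis is stable under base change by (F2), so it suffices to treat $\Nm_f$. For $M\in\sD(X)$, define
\[
\theta\colon f_*M\xrightarrow{\ \mu\ }R\otimes f_\sharp\one\otimes f_*M\simeq R\otimes f_\sharp f^*f_*M\longrightarrow R\otimes f_\sharp M .
\]
Naturality and linearity of $\nu_f$ give $(R\otimes\Nm_f)\circ\theta=f_*(\epsilon\otimes M)$.

The composite $\theta\circ\Nm_f$ is $\mu\otimes f_\sharp M$ followed by $R\otimes f_\sharp\nu_f$. Let $h\colon X\times_YX\to Y$ be the projection. The two factorizations of $h$ give
\[
f_\sharp f^*f_\sharp M\simeq h_\sharp\pr_2^*M\simeq f_\sharp(f^*f_\sharp\one\otimes M).
\]
Under this equivalence, $\mu\otimes f_\sharp M$ becomes $f_\sharp(f^*\mu\otimes M)$. By linearity of $\mu_\delta$, the map $f_\sharp\nu_f$ becomes $f_\sharp(\pr_{2\sharp}\mu_\delta(\one)\otimes M)$. Applying (F2) to the exchange of the two factors identifies $\pr_{2\sharp}\mu_\delta(\one)$ with $\nu_f(\one)$. Hence $\theta\circ\Nm_f=f_\sharp(\epsilon\otimes M)$.

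Extend $\theta$ $R$-linearly to $R\otimes f_*M$. Both of its composites with $R\otimes\Nm_f$ are induced by multiplication by $\epsilon$, so they are equivalences. Thus $R\otimes\Nm_f$ is an equivalence, and so is $\Nm_f$.
\end{proof}

Call an admissible morphism $q$ \emph{split} if $q_\sharp\one\to\one$ has a section in $\sD$. This is stable under base change. Every $M$ is then a retract of $q_\sharp q^*M$, so $q^*$ is conservative.

\begin{lemma}\label{L:permanence}
Let $f\colon X\to Y$ be $\pi$-finite with ambidextrous diagonal. Then $f$ is ambidextrous in each of the following cases.
\begin{enumerate}
\item The map $\Nm_f$ is an equivalence.
\item There are admissible morphisms $u_i\colon Y_i\to Y$, with the $u_i^*$ jointly conservative, such that the base changes of $f$ to the $Y_i$ are ambidextrous.
\item There is a split ambidextrous morphism $q\colon W\to X$ with $fq$ ambidextrous.
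\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply Lemma \ref{L:criterion} with $R=\one$ to the composite $\one\to f_*\one\simeq f_\sharp\one$. In case (2), $u_i^*$ commutes with $f_\sharp$ and $f_*$ and preserves the norm, so (1) applies. In case (3), $\Nm_f$ is an equivalence on $q_\sharp q^*M$ by (F1), and hence on its retract $M$.
\end{proof}

\begin{example}\label{E:etale}
Finite \'etale morphisms are ambidextrous. By Examples \ref{E:universal} and \ref{E:GL} and Lemmas \ref{L:cover} and \ref{L:permanence}, it suffices to consider a smooth scheme as base. The diagonal is open and closed, so $\delta_\sharp=\delta_*$. The norm is then the exchange map $f_\sharp\pr_{2*}\delta_*\to f_*\pr_{1\sharp}\delta_*$. This is an equivalence already on $\sM$, as $f$ is smooth and proper \cite[\S2.4]{CD19}.
\end{example}

We next compare with topology. Betti realization $\Be$ maps $\sM(\C)$ to $\MU$-modules. It induces a functor from $\sD(\C)$ to the category $\sD^{\rm top}$ of $K(n)$-local $\MU$-modules, whose unit has homotopy ring $\Lambda^\wedge_I$ \cite{Hov95}. By the theorem of Hopkins and Lurie \cite[Thm.~5.2.1]{HL13}, all maps of $\pi$-finite spaces are ambidextrous for local systems in $\sD^{\rm top}$. For a $\pi$-finite space $A$, define
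\[
\Be_A\colon\sD(\ul A_\C)\to\mathrm{Fun}(A,\sD^{\rm top}),\qquad M\mapsto\bigl(a\mapsto\Be(a^*M)\bigr).
\]

\begin{lemma}\label{L:betti}
The functors $\Be_A$ satisfy the hypothesis of \textup{(F2)}.
\end{lemma}

\begin{proof}
They commute with pullbacks. By base change, it remains to treat $f\colon A\to\mathrm{pt}$, that is, to show that $\colim_{a\in A}\Be(a^*M)\to\Be(f_\sharp M)$ is an equivalence. Both sides preserve colimits. By Lemma \ref{L:cover} and Example \ref{E:GL}, the category $\sD(\ul A_\C)$ is generated by twists and shifts of the objects $g_\sharp\one$, where $g\colon U\to\ul A_\C$ and $U$ is a smooth $\C$-scheme. Such a $g$ is admissible, as one sees by factoring it through its graph.

For $M=g_\sharp\one$, the map is induced by $\colim_a|U_a|\to|U|$. Here $U_a$ is the fibre of $g$, and $|-|$ is the topological realization of presheaves on smooth $\C$-schemes. This realization factors through \'etale sheaves and preserves their colimits \cite{DI04}. Since $U=\colim_aU_a$ as an \'etale sheaf, the result follows.
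\end{proof}

Betti realization is far from conservative, but it detects the units that we need.

\begin{lemma}\label{L:units}
Let $k\subset\C$ be a number field, and let $X$ be a $k$-stack with a Nisnevich covering by schemes of finite type over $k$. Let $\phi$ be an endomorphism of $\K\in\sM(X)$. If $\Be(\xi^*\phi)$ is an equivalence for every $k$-morphism $\xi\colon\Spec\C\to X$, then $\phi$ is an equivalence.
\end{lemma}

\begin{proof}
Pullback to points is conservative on schemes of finite dimension \cite[Prop.~B.3]{BH21}. So we may assume that $X=\Spec F$ with $F\subset\C$. Put $\pi_jM=\bigoplus_a[\one(a)[2a+j],M]$. Then $\pi_j\MGL=0$ for $j<0$, and $\Be$ identifies $\pi_0\MGL$ with $\MU_*$ \cite[\S8]{Hoy15}.

The Koszul filtration $\K^{(0)}\to\dots\to\K^{(n)}=\K$ has as its $j$th quotient a finite sum of objects $\MGL[v_n^{-1}](a)[2a+j]$. The groups $C_j=\pi_j(\K^{(j)}/\K^{(j-1)})$ form the Koszul resolution of $\Lambda/I$. Thus $\pi_0\K=\Lambda/I=\pi_*\Be(\K)$, and $\phi$ acts on this module by a unit. Lift that unit to $\lambda\in\Lambda$, which acts invertibly on $\K$. It suffices to show that $\psi=\phi-\lambda$ is nilpotent. It vanishes on $\K^{(0)}$.

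For $j\geq1$, the group $\pi_j(\K/\K^{(j-1)})=\mathrm{coker}(C_{j+1}\to C_j)$ injects into $C_{j-1}$, and hence into $\pi_{j-1}\K^{(j-1)}$. So $\pi_j\K^{(j-1)}\to\pi_j\K$ is surjective. Suppose that $\psi^t$ vanishes on $\K^{(j-1)}$. Its restriction to $\K^{(j)}$ factors through $\K^{(j)}/\K^{(j-1)}$, and so lifts to $\K^{(j-1)}$ by this surjectivity. Hence $\psi^{2t}$ vanishes on $\K^{(j)}$. By induction $\psi^{2^n}=0$.
\end{proof}

\begin{remark}\label{R:descent}
Let $F'/F$ be a field extension of degree $p$. The transfer acts on $\pi_0\K=\Lambda/I$ as multiplication by $p$, which is zero. So the \v{C}ech nerve of $\Spec F'$ does not have the motive $\one$ in $\sD(F)$, although it does over $F'$. Thus $\sD(F)\to\sD(F')$ is not conservative.
\end{remark}

For an ambidextrous $q\colon W\to X$ and an endomorphism $x$ of $\one_W$, write $\int_qx$ for the composite
\[
\one\xrightarrow{\ \mu_q\ }q_\sharp\one\xrightarrow{\ q_\sharp x\ }q_\sharp\one\longrightarrow\one .
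\]
We use the same notation in topology, for classes of any degree.

\begin{proposition}\label{P:split}
Let $X$ be as in Lemma \ref{L:units}, let $q\colon W\to X$ be ambidextrous, and let $x$ be an endomorphism of $\one_W$. Suppose that the topological integral of $x$ over the fibre of $q$ at each $\xi$ is a unit modulo $I$. Then $q$ is split.
\end{proposition}

\begin{proof}
By (F2) and Lemma \ref{L:betti}, that integral is $\Be(\xi^*\int_qx)$. So $\K\otimes\int_qx$ is an equivalence by Lemma \ref{L:units}. Hence $\int_qx$ is an equivalence in $\sD(X)$.
\end{proof}

In particular, a finite \'etale cover of such an $X$ of degree prime to $p$ is split. From now on, $k=\Q(\zeta_p)\subset\C$.

\begin{proposition}\label{P:gerbe}
Let $1\to C\to\widetilde G\to G\to1$ be a central extension of finite groups with $|C|=p$. Then $\ul{B\widetilde G}_k\to\ul{BG}_k$ is ambidextrous.
\end{proposition}

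\begin{proof}
The diagonal is finite \'etale. By Example \ref{E:GL} and Lemma \ref{L:permanence}(2), it suffices to treat the base change $f\colon X\to S$ to a smooth affine $k$-scheme. Thus $X=[S'/\widetilde G]$ for a $G$-torsor $S'\to S$. Let $V_0\ne0$ be a representation of $\widetilde G$ over $k$ on which $C$ acts through a faithful character, for example an induced one. Let $V$ be the associated vector bundle on $X$.

We claim that $e(V)$ acts nilpotently on $\K$. By the projective bundle formula, this can be checked on the flag bundle of $V$. There $e(V)$ is a product of classes $t=c_1(L)$. The group $C$ acts trivially on $L^{\otimes p}$, so this bundle descends to the scheme $(S'\times\mathrm{Fl}(V_0))/G$. It is trivial on a finite open cover of that scheme, so $c_1(L^{\otimes p})$ is nilpotent. Now
\[
c_1(L^{\otimes p})=[p](t)=a(t)+t^{p^n}u(t),
\]
where $a$ is a polynomial with coefficients in $I$ and $u(0)=v_n$. The class $a(t)$ acts nilpotently on $\K$. The class $u(t)$ acts invertibly, as one checks on schemes on which $L$ is trivial. So $t$ acts nilpotently, which proves the claim. Replacing $V_0$ by a multiple, we may assume that $e(V)$ vanishes in the $E$-cohomology of $X$.

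Let $N$ be the rank of $V$, and let $g\colon U\to X$ be the complement of the zero section. There is a triangle
\[
\one(N)[2N-1]\xrightarrow{\ \partial\ }g_\sharp\one\longrightarrow\one\xrightarrow{\ e(V)\ }\one(N)[2N].
\]
Hence there is a map $w\colon g_\sharp\one\to E(N)[2N-1]$ such that $w\partial$ is the unit of $E$. We regard $w$ as an $E$-cohomology class on $U$.

The group $\widetilde G$ acts freely on $S'\times(V_0\setminus0)$, so $U$ is a scheme. Indeed, it is the complement of the zero section in the line bundle $\mathcal O(-p)$ on the Severi--Brauer scheme $P=(S'\times\mathbb P(V_0))/G$. Write $M(-)$ for motives over $S$. The fundamental class of $P$ and the boundary map in the Gysin triangle of this line bundle give
\[
[U]\colon\one(N)[2N-1]\longrightarrow M(P)(1)[1]\longrightarrow M(U).
\]
Let $\mu\colon\one\to E\otimes M(X)$ be the image in $X$ of the cap product $w\cap[U]$.

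We compute the realization of the class $\epsilon$ of Lemma \ref{L:criterion} at a complex point of $X$. Over the corresponding point of $S$, the morphism $g$ realizes to the classifying map $S^{2N-1}/C\to BC$. The class $[U]$ lifts a generator of $H_{2N-1}(S^{2N-1}/C;\Z)$, by the Gysin sequence of the circle bundle $S^{2N-1}/C\to\C\mathbb P^{N-1}$. Its transfer $\mathrm{tr}[U]$ is therefore a generator of $\MU_{2N-1}(S^{2N-1})=\Z$, and so equals $\pm\Be(\partial)$. By Lemma \ref{L:betti}, the map $\nu_f$ realizes to the transfer along $\mathrm{pt}\to BC$. Base change and the projection formula for this transfer give
\[
\Be(\epsilon)=\bigl\langle w|_{S^{2N-1}},\mathrm{tr}[U]\bigr\rangle=\pm1 .
\]
View $\epsilon$ as an endomorphism of $\K$. It is an equivalence by Lemma \ref{L:units}, and Lemma \ref{L:criterion} applies.
\end{proof}

The last ingredient is topological. We write $B^m\pi$ for the Eilenberg--MacLane space.

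\begin{lemma}\label{L:top}
Let $m\geq2$, and let $\pi$ be a finite abelian group that is killed by $p$ or has order prime to $p$. There are an elementary abelian $p$-group $H$, a map $s\colon BH\to B^m\pi$ with fibre $F$, and representations $V_1,\dots,V_r$ of $H$ over $k$, such that the elements $\int_Fe(V_i)$ generate the unit ideal of $\Lambda/I$.
\end{lemma}

\begin{proof}
The algebra $K(n)_*(B^m\Z/p)$ is finite-dimensional over $K(n)_*$. It is generated by the image of the cup product map $(B\Z/p)^m\to B^m\Z/p$; see \cite{RW80}, and \cite[\S2]{HL13} for all primes. So the sum of sufficiently many cup products, in separate variables, is surjective on $K(n)$-homology. Taking products, we get a map $s$ that is surjective on $K(n)$-homology whenever $p\pi=0$. If $\pi$ has order prime to $p$, take $H=0$.

Let $\mathfrak m$ be maximal among the homogeneous ideals of $\Lambda/I$. Embed the quotient in $\kappa[u^{\pm1}]$, with $\kappa$ algebraically closed and $|u|=2$. This gives a formal group law of height $n$. It lifts to a complex orientation of the corresponding Lubin--Tate spectrum. Let $K'$ be the Morava $K$-theory of the latter. As a spectrum it is a sum of shifts of $K(n)$, so $s$ is surjective on $K'$-homology.

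By (F1), the topological norm equivalences identify this surjection with
\[
\textstyle\int_s\colon K'^*(BH)\to K'^*(B^m\pi).
\]
So $\int_sx=1$ for some $x$. Restricting to a point gives $\int_Fx=1$. Now $K'^*(BH)$ is spanned over $\kappa[u^{\pm1}]$ by products of first Chern classes of characters, which are classes $e(V)$. Integration is natural for maps of $K(n)$-local spectra. Hence $\int_Fe(V)\notin\mathfrak m$ for some $V$. As $\mathfrak m$ was arbitrary, these elements generate the unit ideal, and finitely many of them suffice.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
We show by induction on $m$ that $m$-finite morphisms are ambidextrous. The case $m\leq0$ is Example \ref{E:etale}, so let $m\geq1$. Diagonals of $m$-finite morphisms are then ambidextrous by induction.

By Example \ref{E:universal}, it suffices to treat maps of $\pi$-finite spaces. By the relative Postnikov tower and (F1), we may assume that the fibre is $B^m\pi$. If $m\geq2$, we factor the map further along a filtration of $\pi$ by characteristic subgroups, so that $\pi$ is as in Lemma \ref{L:top}. The morphism $\Spec k\to\Spec\Q$ is split, since it has degree $p-1$. By Lemmas \ref{L:cover} and \ref{L:permanence}(2), we may therefore work over $k$ and assume that the target is $B\Gamma$, with $\Gamma$ finite. We omit the underlines.

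Suppose that $m=1$, so that $f$ is a map $BG\to B\Gamma$. Let $G_p\subset G$ be a Sylow $p$-subgroup. Then $BG_p\to BG$ is finite \'etale and split. The map $BG_p\to B\Gamma$ is a composite of maps as in Proposition \ref{P:gerbe} and a finite \'etale map. So Lemma \ref{L:permanence}(3) applies.

Suppose that $m\geq2$. Then $f$ is $A_{h\Gamma}\to B\Gamma$ for an action of $\Gamma$ on $A=B^m\pi$, which need not preserve a base point. Let $\Gamma$ act on products indexed by $\Gamma$ by permuting the factors. There is an equivariant map
\[
A\to\textstyle\prod_\Gamma A,\qquad a\mapsto(\gamma a)_\gamma .
\]
This is the canonical map to the Weil restriction along $\mathrm{pt}\to B\Gamma$. Take $s$, $H$, $F$ and $V_i$ from Lemma \ref{L:top}, and put
\[
Z=A\times_{\prod_\Gamma A}\textstyle\prod_\Gamma BH,\qquad q\colon Z_{h\Gamma}\to A_{h\Gamma}.
\]
The fibre of $q$ is $\prod_\Gamma F$, which is $(m-1)$-finite. The fibre of $fq$ is $Z$. It is also $(m-1)$-finite, because $\pi_mBH=0$ and $\pi_mA\to\prod_\Gamma\pi_mA$ is injective. By induction, $q$ and $fq$ are ambidextrous.

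It remains to show that $q$ is split. There is a map $Z_{h\Gamma}\to B(H\wr\Gamma)$. So the representation $\bigoplus_\Gamma V_i$ of $H\wr\Gamma$ gives an algebraic vector bundle $\widetilde V_i$ on $Z_{h\Gamma}$. On a fibre of $q$, the class $e(\widetilde V_i)$ is an external power of $e(V_i)$. Its integral over that fibre is $a_i^{|\Gamma|}$, where $a_i=\int_Fe(V_i)$. These powers still generate the unit ideal of $\Lambda/I$. Choose homogeneous $\lambda_i\in\Lambda$ of the opposite degrees with $\sum_i\lambda_ia_i^{|\Gamma|}\equiv1$ modulo $I$. Proposition \ref{P:split}, applied to $x=\sum_i\lambda_ie(\widetilde V_i)$, shows that $q$ is split. Now apply Lemma \ref{L:permanence}(3).
\end{proof}

\section{Applications to Deligne--Mumford stacks and gerbes}

\subsection{Proper direct images}
Say that a morphism $f\colon X\to Y$ has \emph{property \textup{(P)}} if the canonical maps
\[
f_*M\otimes N\to f_*(M\otimes f^*N)\qquad\text{and}\qquad g_\sharp f'_*\to f_*g'_\sharp
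\]
are equivalences on $\sD$. Here $g\colon T\to Y$ is any admissible morphism, and $f'$, $g'$ are the base changes of $f$, $g$. Property (P) is stable under composition. It can be checked on a Nisnevich covering of $Y$ by admissible morphisms, since pullback along these commutes with all the functors involved.

\begin{proposition}\label{P:proper}
Let $S$ be a scheme of finite type over a field of characteristic zero. Every proper Deligne--Mumford stack $\sX\to S$ has property \textup{(P)}.
\end{proposition}

\begin{proof}
First, $\pi$-finite morphisms have property (P). Indeed, by Theorem \ref{T:main} and (F2), the norms identify the two maps with the projection formula for $f_\sharp$ and the equivalence $g_\sharp f'_\sharp\simeq f_\sharp g'_\sharp$.

Next, let $f$ be a proper morphism from an algebraic space to a scheme. On $\sM$, the functor $f_*$ preserves colimits and satisfies base change and the projection formula. The exchange map is an equivalence when $T$ is a smooth scheme. For these facts see \cite[\S2.4]{CD19} and, for algebraic spaces, \cite{KR24}. By base change, $f'_*$ is computed on the schemes mapping to $T$. So \eqref{eq:sharp} extends the exchange equivalence to all admissible $g$. By the projection formula $f_*$ descends to $\sD$, and $f$ has property (P).

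It remains to treat the coarse moduli map $\sX\to X$. \'Etale locally on $X$, the stack $\sX$ is the quotient of a scheme by a finite group \cite[Lem.~2.2.3]{AV02}. Over a henselian local ring, every \'etale cover is refined by a finite one. So, Nisnevich locally on $X$, the stack $\sX$ has a finite \'etale cover by a scheme, of some constant degree $r$. We may thus assume that $X$ is affine and that such a cover exists. The associated torsor $Z\to\sX$ under the symmetric group $\Gamma=\Sigma_r$ is a scheme, and it is finite over $X$. This gives a factorization
\[
\sX=[Z/\Gamma]\longrightarrow X\times\ul{B\Gamma}\longrightarrow X .
\]
The first morphism is finite and representable, so it has property (P) by Example \ref{E:GL} and the previous paragraph. The second is $\pi$-finite.
\end{proof}

\subsection{Poincar\'e duality}
We use the purity theorem of \cite{CDA24} for $\mathrm{SH}$ of algebraic stacks. Morphisms of finite type have functors $h_!$ that are compatible with composition, and $h_!=h_*$ if $h$ is proper and representable. If $h$ is smooth, then $h_\sharp\simeq h_!(\mathrm{Th}(T_h)\otimes-)$.

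\begin{proof}[Proof of Theorem \ref{T:PD}]
The diagonal $\delta$ of $f$ is finite, so $\delta_*=\delta_!$. Purity for $\pr_1$ gives $\pr_{1\sharp}\delta_*\one\simeq\mathrm{Th}(T_f)$. In $\MGL$-modules this is $\one(d)[2d]$. The projection formulas then give $\pr_{1\sharp}\delta_*M\simeq M(d)[2d]$ for all $M$. Proposition \ref{P:proper}, with $g=f$, yields
\[
f_\sharp M=f_\sharp\pr_{2*}\delta_*M\simeq f_*\pr_{1\sharp}\delta_*M\simeq f_*M(d)[2d].
\]
By the same proposition, $f_*\one\otimes N\to f_*f^*N=\ul{\mathrm{Hom}}(M(\sX),N)$ is an equivalence for all $N$. So $M(\sX)$ is dualizable, with dual $f_*\one\simeq M(\sX)(-d)[-2d]$.

The algebraic Morava $K$-theory spectrum is obtained from $\K$ by killing the remaining polynomial generators of the Lazard ring \cite{LT15}. It therefore has the form $\K\otimes N$. The objects $f_\sharp f^*K(n)$ and $f_*f^*K(n)$ of $\sM(S)$ are local, so the equivalence between them holds in $\sM(S)$ itself. Taking homotopy groups gives the last assertion.
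\end{proof}

\begin{remark}
Composing with the map from the homology of $\sX$ to that of the base field $F$, we obtain a degree map $K(n)^{a,b}(\sX)\to K(n)^{a-2d,b-d}(F)$. It exists for the stacks $\overline{\mathcal M}_{g,r}$ of stable curves, for example, even when $p$ divides the orders of the automorphism groups.
\end{remark}

\subsection{Highly connected gerbes}
The cardinality $\int_A1$ of an $(n-1)$-connected nilpotent $\pi$-finite space $A$ is a unit $K(n)$-locally \cite{CSY21}. The connectivity results of that paper now have motivic forms.

\begin{corollary}
Let $f\colon X\to Y$ be $\pi$-finite. If its fibres are $n$-connected, then $f^*\colon\sD(Y)\to\sD(X)$ is fully faithful. If they are $(n+1)$-connected, then it is an equivalence.
\end{corollary}

\begin{proof}
Suppose that the fibres are $n$-connected. Apply Proposition \ref{P:split}, with $x=1$, to the universal family of Example \ref{E:universal} and to its diagonal. It follows that $f$ and $\delta$ are split.

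By the projection formula, we must show that $f_\sharp\one\to\one$ is an equivalence. Since $f^*$ is conservative, it suffices to treat $\pr_{1\sharp}\one\to\one$. This map has the section $\pr_{1\sharp}\delta_\sharp\one\to\pr_{1\sharp}\one$, which itself has a section because $\delta$ is split. So both maps are equivalences.

If the fibres are $(n+1)$-connected, the first part applies to $\delta$ and gives $\delta_\sharp\delta^*\simeq\id$. Hence the unit $\id=\pr_{1\sharp}\delta_\sharp\delta^*\pr_2^*\to\pr_{1\sharp}\pr_2^*=f^*f_\sharp$ is also an equivalence.
\end{proof}

Thus, for $m>n$, the gerbe of any class in $H^{m+1}(F,\Z/p)$ has the Morava motive of a point. When the class is nonzero, this gerbe has no $F$-point.

\end{document}
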